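\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\eps}{{\varepsilon}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{{\cal E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Spin glass order on a diluted cubic lattice.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the three-dimensional nearest-neighbor Edwards-Anderson model with i.i.d. Gaussian couplings has spin glass order at positive temperature once a suitable small fraction of the bonds is removed. The removed bonds depend on the temperature but not on the couplings. In infinite volume they can be drawn from a translation invariant ergodic distribution, and the spin flip symmetry is then broken with probability one.
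\end{abstract}

\section{Introduction and main result.}

Let $\E$ be a set of nearest-neighbor bonds in the cube $\Lambda_N=\{1,\ldots,N\}^3$ and let $(g_{xy})$ be i.i.d. standard Gaussian random variables. The Edwards-Anderson model \cite{EA} on $\E$ at inverse temperature $\beta$ is the random probability measure
\begin{equation}
G(\sigma)=\frac{1}{Z}\exp\Bigl(\beta\sum_{xy\in\E}g_{xy}\sigma_x\sigma_y\Bigr),\qquad \sigma\in\{-1,1\}^{\Lambda_N}.
\label{EA}
\end{equation}
We write $\la\cdot\ra$ for the average over independent replicas $\sigma^1,\sigma^2$ from $G$, and $\e$ for the average over the disorder. Spin glass order means that the overlap $R_{1,2}=N^{-3}\sum_x\sigma_x^1\sigma_x^2$ does not vanish as $N\to\infty$ at fixed $\beta$, that is,
$$
\e\la R_{1,2}^2\ra=\frac{1}{N^6}\sum_{x,y\in\Lambda_N}\e\la\sigma_x\sigma_y\ra^2
$$
stays bounded away from zero. Our main result is that this occurs for some $\E$ containing nearly all the bonds.

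\begin{theorem}\label{ThMain}
There are constants $C$ and $\beta_0$ with the following property. Let $\beta\geq\beta_0$ and $\eps_\beta=C(\log\beta)^{-1/4}$. For every $N\geq 2$ there is a non-random set $\E$, which omits at most a fraction $\eps_\beta$ of the bonds of $\Lambda_N$, such that
\begin{equation}
\e\la R_{1,2}^2\ra\geq 1-\eps_\beta.
\label{main}
\end{equation}
\end{theorem}\noindent
Since the bound is uniform in $N$, it passes to infinite volume. Given a set of bonds of $\Z^3$ and the couplings, let $m(x)$ be the largest mean of $\sigma_x$ among all infinite-volume Gibbs measures.

\begin{theorem}\label{ThInf}
For every $\beta\geq\beta_0$ there is a translation invariant ergodic random set of bonds of $\Z^3$, independent of the couplings and of density at least $1-2\eps_\beta$, for which $\e\, m(0)^2\geq 1-2\eps_\beta>0$. With probability one, the model has a Gibbs measure that is not invariant under the global spin flip.
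\end{theorem}\noindent
For small $\beta$ the Gibbs measure is almost surely unique on every subgraph of $\Z^3$ (see \cite{Newman}), so the models in Theorem \ref{ThInf} have a phase transition.

The low temperature phase of mean-field spin glasses is now well understood. M. Talagrand \cite{TPF} proved the Parisi formula, D. Panchenko \cite{PU} showed that the Ghirlanda-Guerra identities imply ultrametricity, and P. M. Aronow and P. Lopatto \cite{AL} recently identified the overlap array of the Sherrington-Kirkpatrick model without perturbation. For the Edwards-Anderson model, which this theory was meant to describe, the prior question of whether there is an ordered phase at positive temperature is open in every dimension $d\geq 3$. S. Chatterjee \cite{ChEA} established glassy behavior at zero temperature. S. Franz and F. L. Toninelli \cite{FT} showed that models with a long finite range look like mean-field models on the scale of that range, which leaves larger scales undecided. Order at positive temperature is known on trees \cite{CCST} and on Migdal-Kadanoff hierarchical lattices, where it was proved by P. Collet and J.-P. Eckmann \cite{CE} for very large branching and by Y. R. Pei \cite{Pei} down to effective dimension three. Those trees grow exponentially and the hierarchical lattices have unbounded degrees, so neither can be placed in $\Z^d$. To our knowledge, Theorem \ref{ThMain} gives the first example of spin glass order at positive temperature for i.i.d. symmetric nearest-neighbor Ising couplings on a subgraph of $\Z^d$, for any $d$.

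We do not settle the problem for the undiluted lattice. Our dilution depends on $\beta$ and is strongly correlated: it cuts the lattice into large cubes and reconnects them through a sparse hierarchy of links. For a ferromagnet, order on a subgraph would imply order on the whole lattice, but no such monotonicity is known for spin glasses. We also do not determine whether replica symmetry is broken in these models.

The proof is an induction on scales with two steps. The first, in Section \ref{Sec3}, produces order in a cube from thin two-terminal networks, called cables, whose end-to-end correlation decays like a small power of their length. It is a hierarchical argument in the spirit of F. Dyson \cite{Dyson}, and the effective model resembles the long-range spin glasses of \cite{KAS} and \cite{LPRR}. The mechanism is that a weak random coupling forces the overlaps of two large systems to have the same sign; this is a form of the overlap locking studied in \cite{FPR}, and we derive it in Section \ref{Sec2}. The second step, in Section \ref{Sec4}, produces longer cables from ordered cubes. It uses the series-parallel recursion of the Migdal-Kadanoff lattice (\cite{SY}, \cite{CE}, \cite{Pei}), with an ordered cube in place of each vertex of high degree. The idea of building reliable connections recursively from unreliable ones goes back to E. F. Moore and C. E. Shannon \cite{MS}.

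Three dimensions are just enough for the second step. If $K$ strong Gaussian couplings are put in series and $n$ such chains are put in parallel, the strength is multiplied by about $\sqrt{\pi n}/K$. Because $\pi>1$, one can preserve the strength with $n<K^2$, so the width of the network grows more slowly than its length.

\section{Positivity principle.}\label{Sec2}

Talagrand's positivity principle (\cite{TBook}, \cite{PPos}) says that the overlap becomes essentially nonnegative under a perturbation that enforces the Ghirlanda-Guerra identities. In this section we prove a version for a single Gaussian field, with a rate. Let $G_0$ be a probability measure on a finite set $\Sigma$ and let $v$ map $\Sigma$ into the unit ball of $\Reals^D$. For $y\in\Reals^D$, put
$$
\Phi(y)=\log\sum_\sigma G_0(\sigma)e^{y\cdot v(\sigma)},\qquad G_y(\sigma)=G_0(\sigma)e^{y\cdot v(\sigma)-\Phi(y)}.
$$
Let $\la\cdot\ra_y$ be the average over replicas from $G_y$, and write $v^l=v(\sigma^l)$ and $x^{\pm}=\max(\pm x,0)$.

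\begin{theorem}\label{ThPos}
If $y$ is a centered Gaussian vector with covariance $TI$ and $T\geq e$, then
\begin{equation}
\e\bigl\la(v^1\cdot v^2)^-\bigr\ra_y\leq\frac{10}{\sqrt{\log T}}.
\label{pos}
\end{equation}
\end{theorem}\noindent
As in the proof of ultrametricity in \cite{PU}, we will tilt the measure away from a point sampled from it. The role of the invariance principle of \cite{PU} is played by an inequality.

\begin{lemma}\label{LemCx}
Let $y,y'$ be i.i.d. Gaussian vectors with any mean and covariance $tI$. For any convex Lipschitz function $\Psi$ and any $\lambda\geq 0$,
$$
\e\bigl\la\Psi(y-\lambda v)\bigr\ra_y\leq\e\bigl\la\Psi(y'-\lambda v)\bigr\ra_y.
$$
\end{lemma}\noindent
\textbf{Proof.} We may assume that $\Psi$ is smooth. For $0\leq r\leq 1$, let $y_r$ be a copy of $y$, jointly Gaussian with it, with cross-covariance $rtI$. Since $\nabla_yG_y(\sigma)=G_y(\sigma)(v(\sigma)-\la v\ra_y)$, Gaussian interpolation gives
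\begin{align*}
\frac{d}{dr}\,\e\bigl\la\Psi(y_r-\lambda v)\bigr\ra_y
&=t\,\e\bigl\la(v-\la v\ra_y)\cdot\nabla\Psi(y_r-\lambda v)\bigr\ra_y\\
&=\frac{t}{2}\,\e\bigl\la(v^1-v^2)\cdot\bigl(\nabla\Psi(y_r-\lambda v^1)-\nabla\Psi(y_r-\lambda v^2)\bigr)\bigr\ra_y.
\end{align*}
This is nonpositive because $\nabla\Psi$ is monotone.
\qed

\medskip\noindent
\textbf{Proof of Theorem \ref{ThPos}.} First let $y$ have any mean and covariance $tI$. Put $M=\e\la v\ra_y$ and $\Psi(z)=\Phi(z)-z\cdot M-c$, where $c$ is chosen so that $\e\Psi(y)=0$, and let $V^2=\e\Psi(y)^2$. For a fixed vector $u$ with $|u|\leq 1$, the law of $y-\sqrt{t}u$ has a density with respect to the law of $y$ whose $L^2$ norm is at most $\sqrt{e}$. Hence
\begin{equation}
\e\Psi^+(y-\sqrt{t}u)\leq\sqrt{e}\,V.
\label{shift}
\end{equation}
By Lemma \ref{LemCx} applied to $\Psi^+$, the same bound holds on average when $u=v^1$ is sampled from $G_y$. Next,
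$$
\Psi(y-\sqrt{t}u)-\Psi(y)=\log\bigl\la e^{-\sqrt{t}(v-M)\cdot u}\bigr\ra_y,
$$
and Jensen's inequality gives $\la X^+\ra_y\leq\log(1+\la e^X\ra_y)\leq 1+(\log\la e^X\ra_y)^+$ for any function $X$. Therefore,
$$
\sqrt{t}\,\bigl\la((v-M)\cdot u)^-\bigr\ra_y\leq 1+\Psi^+(y-\sqrt{t}u)+|\Psi(y)|.
$$
We use this with $u=v^1$ and with $u=M$. Since
$$
v^1\cdot v^2=(v^2-M)\cdot v^1+(v^1-M)\cdot M+|M|^2,
$$
we obtain from (\ref{shift}) that
\begin{equation}
\e\bigl\la(v^1\cdot v^2)^-\bigr\ra_y\leq\frac{2+6V}{\sqrt{t}}.
\label{onescale}
\end{equation}

It remains to find scales $t$ at which $V$ is much smaller than $\sqrt{t}$. For this we use the relation between variance and chaos in the disorder (see \cite{ChBook}). Represent the vector in the theorem as $W_T$, where $W$ is a standard Brownian motion. Let $M_h=\e(\nabla\Phi(W_T)\mid W_h)$, which is a martingale in $h$, and let $a(t)=\e|M_{T-t}|^2\in[0,1]$. We apply (\ref{onescale}) conditionally on $W_{T-t}$ and denote the corresponding $V$ by $V_t$. By It\^o's formula, $\Psi(W_T)=\int_{T-t}^T(M_h-M_{T-t})\cdot dW_h$, so
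$$
\frac{\e V_t^2}{t^2}=\frac{1}{t^2}\int_0^t\bigl(a(h)-a(t)\bigr)\,dh=-\frac{d}{dt}\Bigl(\frac{1}{t}\int_0^ta(h)\,dh\Bigr).
$$
Thus $\int_1^Tt^{-2}\,\e V_t^2\,dt\leq 1$. Integrating (\ref{onescale}) over $[1,T]$ against $dt/t$ and using the Cauchy-Schwarz inequality, we find that $\log T$ times the left hand side of (\ref{pos}) is at most $4+6\sqrt{\log T}$.
\qed

\section{From cables to long-range order.}\label{Sec3}

In this section we reduce Theorem \ref{ThMain} to the existence of cables. By a \emph{network} we mean a finite graph with two marked vertices $x,y$, its terminals, and with i.i.d. couplings $\beta g$ on its bonds. Summing over all the other spins gives a weight proportional to $e^{J\sigma_x\sigma_y}$, or equivalently to $1+t\sigma_x\sigma_y$ with $t=\tanh J$. We call $J$ the coupling of the network. Changing the signs of the couplings at one terminal shows that $J$ is symmetric. When networks are joined in series, their values of $t$ are independent and multiply.

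Fix $\gamma\in[0.99,1)$ and put
\begin{equation}
\theta=\frac{1-\gamma}{300},\qquad\kappa=\frac{\theta^2}{10}.
\label{theta}
\end{equation}
A \emph{cable} of length $L$ is a network in $\Z^3$ with terminals $(0,0,0)$ and $(L,0,0)$ which lies in the spindle
\begin{equation}
\Bigl\{x:\ 0\leq x_1\leq L,\ \ \max(|x_2|,|x_3|)\leq\tfrac{1}{3}\min(x_1,L-x_1)^\gamma\Bigr\}
\label{spindle}
\end{equation}
and satisfies $\e t^2\geq L^{-\kappa}/2$. It can be placed along any lattice segment of length $L$.

\begin{theorem}\label{ThCube}
There are $C$ and $\beta_1$, depending only on $\gamma$, such that the following holds for $\beta\geq\beta_1$ and $\eps_\beta=C(\log\beta)^{-1/4}$. Suppose that cables of all lengths $L\leq N$ exist at this $\beta$. Let $U$ be either $\Lambda_N$ or the union of its two faces perpendicular to the first axis. Then there is a set $\E$, which omits at most a fraction $\eps_\beta$ of the bonds of $\Lambda_N$, such that
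\begin{equation}
\frac{1}{|U|^2}\sum_{x,y\in U}\e\la\sigma_x\sigma_y\ra^2\geq 1-\eps_\beta.
\label{cube}
\end{equation}
\end{theorem}\noindent
\textbf{Proof.} Throughout the proof, constants depend only on $\gamma$ and $\beta$ is large. Let $\tau_x=\sigma_x^1\sigma_x^2$. For any $\E$ and any bond $xy\in\E$, Gaussian integration by parts gives
\begin{equation}
\e\la|\tau_x-\tau_y|\ra=1-\e\la\sigma_x\sigma_y\ra^2=\frac{1}{\beta}\,\e\, g_{xy}\la\sigma_x\sigma_y\ra\leq\frac{1}{\beta}.
\label{rigid}
\end{equation}
If $N\leq\beta^{0.9}$, we keep all the bonds and (\ref{cube}) follows from (\ref{rigid}). For larger $N$ we will construct $\E$ at random, independently of the couplings, and prove (\ref{cube}) on average. From now on $\e$ includes this randomness.

\smallskip\noindent
\emph{Step 1. The hierarchy of cubes.} For a cube with $s$ sites on a side, put
$$
k=\lceil s^\theta\rceil,\quad\ell=\lceil s^{48\theta}\rceil,\quad p=\lceil s^{100\theta}\rceil,\quad\Delta=\lceil s^{1-200\theta}\rceil,\quad s'=\lfloor s/k\rfloor-(p+1)\Delta.
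$$
If $s>\beta^{0.9}$, we divide the cube as follows. In each of its three coordinate intervals we place $k$ disjoint \emph{cells}. A cell consists of a \emph{room} of $s'$ consecutive sites and an adjacent \emph{margin} of $(p+1)\Delta$ sites. The margin is to the right of the room, except in the last cell, where it is to the left. We position the cells so that both endpoints of the interval lie in rooms. The $k^3$ products of three rooms are the \emph{children} of the cube. The \emph{exit face} of a child is its face perpendicular to the first axis on the side of its margin. For $q\leq p$, site number $q\Delta$ of each margin is called a \emph{$q$-mark}, and \emph{track $q$} of the cube is the set of its sites with at least two coordinates that are $q$-marks. Each track is a connected grid of lines, and the tracks are disjoint from each other and from the children.

Starting with $\Lambda_N$, we divide until the side is at most $\beta^{0.9}$. The resulting cubes are called \emph{blocks}, and we put all bonds inside blocks into $\E$. For a block, the $q$-mark is site number $q\Delta$ of each coordinate interval. Its track $q$, for $q\leq p$, is a single site, called a \emph{port}: the site of the exit face whose last two coordinates are $q$-marks.

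Let $s_0<s_1<\cdots$ be the sides of the successive generations, from the blocks up to $\Lambda_N$. At each division,
\begin{equation}
\frac{s}{2k}\leq s'\leq s^{1-\theta},\qquad ks'\geq s(1-Cs^{-99\theta}),\qquad\Delta(s')\geq s^\gamma+1.
\label{sizes}
\end{equation}
In particular, $s_0\geq\beta^{0.8}$ and $\log s_j$ grows geometrically. It follows that the blocks contain all but a fraction $\beta^{-c}$ of the bonds of $\Lambda_N$ and of the sites of $U$, for some $c>0$. From now on we consider only those cubes of the hierarchy that meet $U$. All such cubes in one generation have the same number of such children, which lies between $k^2$ and $k^3$.

\smallskip\noindent
\emph{Step 2. The links.} An \emph{address} $a$ in a cube $Q$ of generation $j$ is a chain of cubes $Q_0\subset\cdots\subset Q_j=Q$, one from each generation, together with a track $q_i$ in each $Q_i$. Its port is denoted by $x(a)$. If $Q\neq\Lambda_N$, the address determines a path from $x(a)$ to the exit face of $Q$. Suppose that the path has reached a site of the exit face of $Q_{i-1}$ whose last two coordinates are $q_{i-1}$-marks of $Q_{i-1}$. It continues along the first axis and then along the second, each time up to the $q_i$-mark of $Q_i$ in the same cell. These two segments form a \emph{connector}, which ends on track $q_i$. The path then follows that track along the third axis to a nearest $q_i$-mark, and along the first axis to the exit face of $Q_i$.

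Each cube $Q$ other than a block proposes $\ell$ \emph{links}, all proposals being independent. A proposal consists of a uniform track $q$ of $Q$, two independent uniform children $B,B'$, and independent uniform addresses $a$ in $B$ and $a'$ in $B'$. It \emph{requests} the track $q$ and the tracks in $a$ and $a'$. We accept it if $B\neq B'$ and none of these tracks is requested by another proposal of $Q$ or of a cube inside $Q$. When $B\neq B'$, the proposal determines a path from $x(a)$ to $x(a')$: we take the paths of the two addresses, extend them by connectors to track $q$, and join them on this track by a self-avoiding path of at most four segments. This path has at most eight segments in each generation.

The paths of accepted links are self-avoiding and pairwise disjoint. Indeed, they use different tracks. A connector has its third coordinate in a room, so it meets the tracks of the parent only at its last site. Connectors from different children lie in different products of cells, and connectors from different tracks of one child lie at different heights.

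We now replace every segment by a cable, and check that this creates no new intersections. Consider the segments that lie in a cube of side $s$ outside its children. Their spindles have radius at most $s^\gamma/3$ and stay inside the cube. They meet the children and the faces of the cube only at their tips. The coordinates of the endpoints of these segments are marks of the cube, marks of its children, or endpoints of rooms. By (\ref{sizes}), distinct numbers of this kind differ by at least $s^\gamma$. Hence disjoint segments have disjoint spindles. By (\ref{spindle}), the spindles of consecutive segments share only a tip.

Finally, we weaken each link on purpose. Let $\mu_b=\e\tanh^b(\beta g)$ for $b=2,4$. As $\beta\to\infty$,
$$
\beta(1-\mu_b)\to\sqrt{2/\pi}\int_0^\infty(1-\tanh^bx)\,dx,
$$
and the integral equals $1$ for $b=2$ and $4/3$ for $b=4$. Thus $\mu_4\leq\mu_2^{5/4}$. For a link of a cube $Q$ of side $s=s_j$, let $r$ be the least integer with $\mu_2^r\leq s^{-40\theta}$, so that $r\leq C\beta\log s\leq s^{1.2}$. We take one segment of the link on the track of $Q$; its length is at least $s^\gamma$. Instead of one cable, we use two cables with a zigzag path of exactly $r$ bonds between them. The zigzag fits in a square of side $s^{0.7}$ at the middle of the segment, so the three pieces fit in the original spindle. The bonds of all accepted links complete the set $\E$.

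Each link is a network whose terminals are two ports. It consists of the zigzag and at most nine cables in each generation, in series. Since $\sum_{i\leq j}\log s_i\leq\theta^{-1}\log s$, the choice (\ref{theta}) gives
\begin{equation}
\e t^2\geq s^{-40\theta}\prod_{i=1}^js_i^{-10\kappa}\geq s^{-41\theta},\qquad\e t^4\leq\mu_4^r\leq s^{-50\theta},
\label{moments}
\end{equation}
for every value of the proposal with $B\neq B'$. After summing over the spins outside the blocks, an accepted link contributes a factor $1+t\sigma_{x(a)}\sigma_{x(a')}$ to the Gibbs weight. Given the proposals, these factors are independent.

\smallskip\noindent
\emph{Step 3. Overlaps of siblings have the same sign.} Call an address in $Q$ \emph{free} if none of its tracks is requested by a proposal of $Q$ or of a cube inside $Q$. Let $R_Q$ be the average of $I(a\mbox{ is free})\,\tau_{x(a)}$ over all addresses $a$ in $Q$. We claim that, for two distinct children $B_1,B_2$ of a cube $Q$ of side $s=s_j$,
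\begin{equation}
\e\bigl\la(R_{B_1}R_{B_2})^-\bigr\ra\leq\frac{C}{\sqrt{\log s}},
\label{signs}
\end{equation}
where the Gibbs measure is that of the whole cube $\Lambda_N$.

We first make the links of $Q$ independent of the rest. Since $k^2\geq s/s'$ at every division, a uniform address in a cube of generation $j$ passes through a given cube of generation $i\leq j$ with probability at most $s_i/s_j$. Hence the expected number of proposals of larger cubes that request a track of $Q$ is at most $\sum_{i>j}2\ell(s_i)s/s_i\leq Cs^{48\theta}$. A proposal of $Q$ shares a track with any given other proposal with probability at most $C\sum_{i\leq j}s_i/(s\,p(s_i))\leq Cs^{-100\theta}$. Outside an event of probability $Cs^{-4\theta}$, therefore, the proposals of $Q$ share no track with each other or with proposals of larger cubes. At this cost, we may change the rule for including the factors $1+t\sigma_{x(a)}\sigma_{x(a')}$ as follows. A proposal of $Q$ is accepted exactly when $B\neq B'$ and both addresses are free, and all other proposals are decided without regard to those of $Q$.

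We condition on all proposals and couplings other than those of the links of $Q$. This fixes the functions $R_{B_1}$ and $R_{B_2}$, and the $\ell$ factors coming from $Q$ are now i.i.d. Let $\cal A$ be the set of possible values of a proposal. For $\alpha\in{\cal A}$, let $\chi_\alpha=\sigma_{x(a)}\sigma_{x(a')}$, and let $c_\alpha$ equal $\e t^2$ if $\alpha$ would be accepted and zero otherwise. Following Lindeberg's method (as in \cite{CH}), we replace the factors one at a time by independent copies of $e^X$, where
$$
X=\sum_{\alpha\in{\cal A}}\sqrt{c_\alpha/|{\cal A}|}\;g_\alpha\chi_\alpha
$$
with i.i.d. standard Gaussian $g_\alpha$. To estimate one replacement, fix the other factors. Let $F(z)$ be the Gibbs average of $(R_{B_1}R_{B_2})^-$ when the remaining factor is $\exp\sum_\alpha z_\alpha\chi_\alpha$. The function $F$ and its partial derivatives up to order four are bounded by absolute constants. For both choices of the factor, the expectation of $F$ is
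\begin{equation}
F(0)+\frac{1}{2|{\cal A}|}\sum_{\alpha\in{\cal A}}c_\alpha\,\partial_\alpha^2F(0)+O(s^{-50\theta}).
\label{lindeberg}
\end{equation}
For the link, this follows from the symmetry of $t$ and (\ref{moments}), using Taylor's formula when $|t|\leq 1/2$ and the boundedness of $F$ when $|t|>1/2$. For $e^X$, it follows by differentiating twice in the variance, which gives the error $O(\max_\alpha c_\alpha^2)$, and $c_\alpha^2\leq s^{-50\theta}$ by (\ref{moments}). By (\ref{lindeberg}), all $\ell$ replacements together cost at most $Cs^{-2\theta}$.

Now consider the indices $\alpha$ with $B=B_1$ and $B'=B_2$. By the first bound in (\ref{moments}), the sum of the $\ell$ copies of $X$ has, in distribution, an independent Gaussian summand with covariance
$$
TR_{B_1}R_{B_2},\qquad T=\ell\,s^{-41\theta}k^{-6}\geq s^\theta/64.
$$
The kernel $R_{B_1}R_{B_2}$ has the form $v(\sigma^1)\cdot v(\sigma^2)$ with $|v|\leq 1$. Applying Theorem \ref{ThPos} to this summand, conditionally on everything else, proves (\ref{signs}).

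\smallskip\noindent
\emph{Step 4. Summing over the generations.} For real numbers $r_1,\ldots,r_n$, let $A_\pm$ be the average of the $r_i^\pm$. Then
$$
\frac{1}{n}\sum_i|r_i|-\Bigl|\frac{1}{n}\sum_ir_i\Bigr|=2\min(A_+,A_-)\leq 2\sqrt{A_+A_-}=\Bigl(\frac{2}{n^2}\sum_{i,i'}(r_ir_{i'})^-\Bigr)^{1/2}.
$$
The proposals of $Q$ request at most $\ell$ tracks of $Q$ and at most $2\ell$ tracks in each lower generation. By the count in Step 3, they affect at most a fraction $C\ell s^{-100\theta}$ of the addresses in $Q$. So $R_Q$ differs by at most $Cs^{-52\theta}$ from the average of $R_B$ over the $n$ children $B$ of $Q$, and (\ref{signs}) gives
$$
\e\la|R_Q|\ra\geq\frac{1}{n}\sum_B\e\la|R_B|\ra-C(\log s)^{-1/4}.
$$
For a block, (\ref{rigid}) gives $\e\la|R_Q|\ra\geq 1-3s_0/\beta$. Since $\log s_j$ grows geometrically, the errors add up to at most $C(\log\beta)^{-1/4}$. Therefore $\e\la R_{\Lambda_N}^2\ra\geq 1-C(\log\beta)^{-1/4}$.

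On the other hand, $\la R_{\Lambda_N}^2\ra$ is at most the average of $\la\sigma_{x(a)}\sigma_{x(a')}\ra^2$ over all pairs of addresses in $\Lambda_N$. A uniform address lies in a uniform block among those that meet $U$. By (\ref{rigid}), replacing a port by any other site of its block changes the expectation by at most $3s_0/\beta$. These blocks contain equal numbers of sites of $U$ and cover all but a fraction $\beta^{-c}$ of $U$. This proves (\ref{cube}) on average, and hence for some value of $\E$.
\qed

\section{Proof of Theorems \ref{ThMain} and \ref{ThInf}.}\label{Sec4}

We will construct cables of all lengths by induction, using Theorem \ref{ThCube} at each stage. We begin with estimates for the series and parallel operations. For two networks in series, the quantities $u=e^{-2|J|}$ combine as $u=(u_1+u_2)/(1+u_1u_2)$. Hence, for any number of networks in series,
\begin{equation}
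\max_ie^{-2|J_i|}\leq e^{-2|J|}\leq\sum_ie^{-2|J_i|}.
\label{series}
\end{equation}
Since $\e\,e^{-2\beta|g|}I(\beta|g|>z)\leq e^{-2z}/\beta$, Markov's inequality shows that a plain path of $L$ bonds satisfies
\begin{equation}
0\leq\p(|J|\leq z)-\p\Bigl(\min_{i\leq L}\beta|g_i|\leq z\Bigr)\leq\frac{L}{\beta},\qquad z\geq 0.
\label{path}
\end{equation}
The next lemma contains the gain that makes three dimensions sufficient.

\begin{lemma}\label{LemSum}
Let $K$ be a sufficiently large multiple of $100$ and let $n=(0.9K)^2$. Let $X_1,\ldots,X_n$ be i.i.d. and symmetric, with $|X_i|=\min(Y_i,Z_i)$. Here $Y_i$ and $Z_i$ are independent, $Z_i$ is exponential with rate $\rho=\sqrt{2/\pi}/10$, and
\begin{equation}
\p(Y_i>y)\geq\bigl((1-K^{-2}-y/K)^+\bigr)^K,\qquad y\geq 0.
\label{Ytail}
\end{equation}
Then $S=X_1+\cdots+X_n$ satisfies $\p(|S|\leq Kx)\leq x+K^{-2}/4$ for all $x\geq 0$.
\end{lemma}\noindent
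\textbf{Proof.} Suppose that this fails for a sequence of distributions with $K\to\infty$. Since $|X_i|\leq Z_i$, along a subsequence $\e X_i^2\to b<\infty$ and $S/\sqrt{n}$ converges in distribution to $N(0,b)$. By (\ref{Ytail}) and Fatou's lemma,
$$
b\geq\int_0^\infty 2ye^{-(1+\rho)y}\,dy>1.6.
$$
Call an index $i$ regular if $Z_i\leq 1<Y_i$. This has probability at least $2c$ for an absolute constant $c>0$. So the event $\Omega$ that there are at least $\lfloor cn\rfloor$ regular indices fails with probability exponentially small in $n$. Given the set of regular indices, the corresponding $X_i$ are i.i.d. with a fixed bounded density, and they are independent of the other terms. Thus, conditionally on $\Omega$, the sum $S'$ over the first $\lfloor cn\rfloor$ regular indices is independent of $S-S'$.

The local limit theorem (\cite{Petrov}, Chapter VII) states that, for centered i.i.d. variables with a bounded density and finite variance, the densities of the normalized sums converge uniformly to the Gaussian density. Applying it to $S'$, we see that the conditional densities of $S/\sqrt{n}$ are uniformly within $o(1)$ of functions with a common Lipschitz constant. Together with the convergence in distribution, this implies that they converge uniformly to the density of $N(0,b)$. For large $K$ and all $x\geq 0$, therefore,
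$$
\p(|S|\leq Kx)\leq\p(\Omega^c)+\frac{2Kx}{\sqrt{n}}\cdot\frac{1}{\sqrt{3.2\pi}}\leq\frac{K^{-2}}{4}+0.71x,
$$
which is a contradiction.
\qed

\medskip\noindent
\textbf{Proof of Theorem \ref{ThMain}.} Given $K$, define $\gamma$ by $K^\gamma=0.99K$. Then $\kappa$ in (\ref{theta}) is a constant multiple of $(\log K)^{-2}$. We fix $K$ so large that Lemma \ref{LemSum} applies, $\gamma\geq 0.99$ and $24/K\leq\kappa$. Below we choose a large constant $A\geq K^2$, and after that we take $\beta$ large.

A \emph{wire} of length $L$ and width $w$ is a network in a box $[0,L]\times D$, where $D$ is a square of $w\times w$ sites, with the following two properties. First, its terminals are its only vertices in the two end planes, and they lie on a line parallel to the first axis. Second, its coupling satisfies
\begin{equation}
\p(|J|\leq Ax)\leq x+K^{-2},\qquad x\geq 0.
\label{wire}
\end{equation}
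Integrating (\ref{wire}) gives $\e(1-t^2)\leq A^{-1}+K^{-2}\leq 2K^{-2}$. We will construct wires $W_j$ of widths and lengths
$$
w_j=100(0.99K)^j,\qquad L_0=\lfloor\beta/A\rfloor,\qquad L_{j+1}=KL_j+\frac{KL_0}{10}+2w_{j+1}.
$$
For large $\beta$ and all $j$, these numbers satisfy
\begin{equation}
K^jL_0\leq L_j,\qquad w_{j+1}\leq L_j,\qquad L_{j+1}\leq 2KL_j,\qquad w_j\leq\tfrac{1}{3}L_j^\gamma.
\label{growth}
\end{equation}
For $W_0$ we take a straight path, which satisfies (\ref{wire}) by (\ref{path}). Suppose that $W_0,\ldots,W_j$ have been constructed.

\smallskip\noindent
\emph{Step 1. Cables of all lengths $L\leq L_j$ exist.} We fill each half of the segment $[0,L]$, working from the middle toward the end. If the remaining distance $h$ is at least $2L_0$, we lay a copy of the longest wire $W_i$ with $2L_i\leq h$. Otherwise we finish with a straight path. Each copy of $W_i$ is at distance at least $L_i$ from both ends, so it lies in the spindle (\ref{spindle}) by (\ref{growth}). When $W_i$ is used we have $h<2L_{i+1}\leq 4KL_i$, so it is used at most $4K$ times in each half. At most $\log L$ values of $i$ occur. Each of the two straight paths is shorter than two copies of $W_0$. Therefore,
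$$
\e t^2\geq(1-2K^{-2})^{8K\log L+4}\geq\tfrac{1}{2}L^{-24/K}\geq\tfrac{1}{2}L^{-\kappa}.
$$

\smallskip\noindent
\emph{Step 2. Construction of $W_{j+1}$.} A \emph{chain} consists of $K$ copies of $W_j$ and a straight path of $KL_0/10$ bonds, in series along one line. We divide a square of side $w_{j+1}$ into $n=(0.9K)^2$ slots of side $1.1w_j$, and we will place one chain in each slot. Since a chain has width $w_j$, the line through the terminals of the $i$th chain can be put at any site of a certain square $D_i$ of side $w_j/10$.

By Step 1 and (\ref{growth}), Theorem \ref{ThCube} applies to a cube of side $w_{j+1}$, with $U$ the union of its left and right faces. We regard the $D_i$ as subsets of the right face, of which each occupies a fraction at least $(10K)^{-2}$. By averaging in (\ref{cube}), we find a site $x_0$ on the left face and sites $x_i\in D_i$ such that
\begin{equation}
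\sum_{i\leq n}\bigl(1-\e\la\sigma_{x_0}\sigma_{x_i}\ra^2\bigr)\leq 400K^2n\,\eps_\beta.
\label{hub}
\end{equation}
We attach one more bond $ox_0$ on the left of the cube and call the resulting graph a \emph{hub}. We attach the $i$th chain at $x_i$. At the far ends of the chains we attach the mirror image of the hub, whose corresponding sites are $x_i'$ and $o'$. This network, with terminals $o$ and $o'$, is $W_{j+1}$. It has the required length and width.

\smallskip\noindent
\emph{Step 3. Verification of (\ref{wire}).} Let $J_1,\ldots,J_n$ be the couplings of the chains. Let $Y_i$ be $K/A$ times the smallest absolute coupling among the $K$ wires of the $i$th chain. By (\ref{wire}) for $W_j$, it satisfies (\ref{Ytail}). By (\ref{path}), $K/A$ times the absolute coupling of the straight path converges in distribution to an exponential variable with rate $\rho$, as $\beta\to\infty$ and then $A\to\infty$. By (\ref{series}), $|J_i|$ is within $\frac{1}{2}\log(K+1)$ of the smallest absolute coupling among the $K+1$ pieces of the chain. So we can couple $KJ_i/A$ with the variables $X_i$ of Lemma \ref{LemSum} in such a way that their differences tend to zero in probability, uniformly in $j$. It follows that we can fix $A$, independently of $j$, so that for all large $\beta$,
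\begin{equation}
\p\Bigl(\Bigl|\sum_{i\leq n}J_i\Bigr|\leq Ax+1\Bigr)\leq x+\frac{3}{4}K^{-2},\qquad x\geq 0.
\label{chains}
\end{equation}
With $A$ fixed, the straight paths also ensure that $\sum_i|J_i|$ is bounded in probability, uniformly in $j$ and in large $\beta$.

Consider the two hubs on their own, without the chains. Let $\eta_i$ and $\eta_i'$ be the signs of $\la\sigma_o\sigma_{x_i}\ra$ and $\la\sigma_{o'}\sigma_{x_i'}\ra$. Let $\delta$ be the Gibbs probability that at least one of the relations
$$
\sigma_{x_i}=\eta_i\sigma_o,\qquad\sigma_{x_i'}=\eta_i'\sigma_{o'},\qquad i\leq n,
$$
fails. By spin flip symmetry in each hub, this probability is unchanged by conditioning on $\sigma_o$ and $\sigma_{o'}$. By (\ref{hub}) and (\ref{rigid}), $\e\delta\to 0$ as $\beta\to\infty$, uniformly in $j$. In $W_{j+1}$, the weight of $(\sigma_o,\sigma_{o'})$ is proportional to the conditional average of $\exp\sum_iJ_i\sigma_{x_i}\sigma_{x_i'}$ over the two hubs. This average equals
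$$
(1+\zeta)\exp\Bigl(\sigma_o\sigma_{o'}\sum_{i\leq n}\eta_i\eta_i'J_i\Bigr),\qquad|\zeta|\leq\delta\exp\Bigl(2\sum_{i\leq n}|J_i|\Bigr).
$$
Hence, for $\beta$ above a threshold that does not depend on $j$, the coupling of $W_{j+1}$ is within $1$ of $\sum_i\eta_i\eta_i'J_i$ with probability at least $1-K^{-2}/4$. The $J_i$ are independent, symmetric and independent of the hubs, so this sum has the same distribution as $\sum_iJ_i$. Now (\ref{chains}) gives (\ref{wire}) for $W_{j+1}$.

\smallskip
None of the conditions on $\beta$ depended on $j$. So for every $\beta\geq\beta_0$ the induction produces all the wires $W_j$, and by Step 1 it produces cables of all lengths. Theorem \ref{ThCube} with $U=\Lambda_N$ finishes the proof.
\qed

\medskip\noindent
\textbf{Proof of Theorem \ref{ThInf}.} We may assume that $\beta_0$ is so large that $\eps_\beta<1/2$. Let $m_r(x)$ be the largest mean of $\sigma_x$ in the cube of radius $r$ around $x$, over all boundary conditions. As $r\to\infty$ it decreases to $m(x)$, because limit points of the maximizing finite-volume measures are Gibbs measures. Take the set $\E$ from Theorem \ref{ThMain} and view it as a set of bonds of $\Z^3$. If $y$ is outside the cube of radius $r$ around $x$, then conditioning on the spins outside this cube gives $|\la\sigma_x\sigma_y\ra|\leq m_r(x)$. By (\ref{main}),
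$$
\frac{1}{N^3}\sum_{x\in\Lambda_N}\e\, m_r(x)^2\geq 1-\eps_\beta-\frac{(2r+1)^3}{N^3}.
$$
Translate $\E$ so that a uniform site of $\Lambda_N$ moves to the origin, and take a limit in distribution along a subsequence $N\to\infty$. The limit is translation invariant and has density at least $1-\eps_\beta$. The average of $m_r(0)^2$ over the couplings depends on finitely many bonds, so in the limit $\e\,m_r(0)^2\geq 1-\eps_\beta$ for every $r$. Hence $\e\,m(0)^2\geq 1-\eps_\beta$.

For some ergodic component of the limit, the density and $\e\,m(0)^2$ add up to at least $2-2\eps_\beta$, so each is at least $1-2\eps_\beta$. Together with the i.i.d. couplings, this component is still ergodic. Therefore, with probability one, $m(x)>0$ for some $x$, and a Gibbs measure attaining $m(x)$ is not invariant under the spin flip.
\qed

\end{document}
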